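\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}

\title{A universal logarithmic law for random sequential packing\\ of convex bodies in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

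\begin{abstract}
We study random sequential packing of translates of an arbitrary convex body in $\R^d$ for large $d$. We prove that after $t$ attempts per excluded volume, the number of accepted particles per excluded volume is $\log(1+t)+o(1)$, whatever the body. This holds up to a superexponential time determined by a polar projection body, which ranges from $d^{(1/2-o(1))d}$ for balls to $d^{(1-o(1))d}$ for cubes. Consequently, the saturation density is at least $(1/2-o(1))2^{-d}d\log d$ for every symmetric convex body, and at least $(1-o(1))2^{-d}d\log d$ for cubes. For bodies such as the cube, the mean-field dynamics is linearly unstable. We show that convexity always makes the instability too slow to develop, because the minimum of $\sin(x)/x$ exceeds $-1/4$.
\end{abstract}

\section{Introduction}

In random sequential adsorption (RSA), copies of a fixed body arrive one after another at random positions, and each copy is kept if it meets none of those kept before. Introduced by R\'enyi \cite{renyi} for intervals and by Pal\'asti \cite{palasti} for cubes, it is the basic model of irreversible deposition \cite{evans}. It is also the random greedy algorithm for building a packing. In fixed dimension, laws of large numbers and central limit theorems are known \cite{penrose,spy}, but they do not identify the density.

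In high dimensions, one expects the geometry to fade and RSA to behave like the greedy algorithm on an Erd\H os--R\'enyi graph, see for instance \cite{dlm}. At mean degree $t$, that algorithm accepts a fraction $\log(1+t)/t$ of the vertices \cite{mcdiarmid}. For bounded $t$, such a comparison is a matter of local convergence \cite{kmms}. However, the density grows only logarithmically, so the question that matters is how long the mean-field law persists. Here the predictions disagree even for balls. Torquato, Uche and Stillinger \cite{tus} argued for a saturation density of order $2^{-d}d$, whereas later work suggests $2^{-d}d\log d$ \cite{torquato,zt}; see also \cite{dk}. Packings of the latter density were constructed by Campos, Jenssen, Michelen and Sahasrabudhe \cite{cjms} for balls and by Schildkraut \cite{schildkraut} for symmetric convex bodies. Their construction regularizes the conflict graph as it proceeds, so it does not describe RSA. For cubes, there is reason to doubt the mean-field law altogether, since the equilibrium gas of parallel cubes is predicted to order at a bounded multiple of the density $2^{-d}$ \cite{kirkpatrick}.

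We prove the mean-field law for every convex body, with an additive error tending to zero, over a superexponential range of times. The range is given by an affine invariant of the body. It follows that plain RSA attains the densities of \cite{cjms,schildkraut}, and that the order $2^{-d}d$ is incorrect for every symmetric convex body. We expect the resulting lower bound on the saturation density to be asymptotically sharp, but we do not prove a matching upper bound, see Remark \ref{rem:upper}.

The proof is guided by the following heuristic. Let $Q$ be the excluded body, of volume one. In the linearized mean-field dynamics, a density wave of frequency $\xi$ is multiplied by $(1+t)^{-\widehat{\one_Q}(\xi)}$. For the cube, some waves therefore grow like a fixed power of $t$. Local fluctuations are only exponentially small in $d$, so that direct error propagation stops at exponential times. However, the rapidly growing waves are few, and the noise excites them with a total amplitude of only about $d^{-d/4}$. Moreover, convexity gives $\widehat{\one_Q}>-0.218$, and the relevant times are at most $d^d$. Since $0.218<1/4$, the instability never becomes visible.

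To make this rigorous, we use an exact commutation relation between the RSA generator and the insertion of a particle. It represents the influence of one particle through the graph Laplacian of the space that is still available. This is in the spirit of the Bakry--\'Emery calculus \cite{be} and of the Bochner identities for reversible birth-and-death dynamics \cite{bcdp,kko,gjmpps}, where the negative spectrum of the interaction also plays the central role. In our setting, the dynamics is irreversible and the curvature may be negative. We compensate for this with an inequality of Nash type \cite{nash} on the random available set. The use of the polar projection body to control large overlaps is taken from \cite{schildkraut}, where it is credited to Naor.

The paper is organized as follows. Section \ref{sec:model} defines the model and states the results, and Section \ref{sec:ex} gives examples. Section \ref{sec:main} reduces the main theorem to a spectral estimate and a concentration estimate. These are proved in Sections \ref{sec:spec} and \ref{sec:conc}, respectively.

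\section{Model and main results}\label{sec:model}

\subsection{Model definition}

Let $C\subseteq\R^d$ be a convex body, not necessarily symmetric. The translates $x+C$ and $y+C$ meet if and only if $x-y$ lies in the symmetric convex body $Q:=C-C$. We write $|\cdot|$ for volume, put $Q_x:=x+Q$, and always scale $C$ so that $|Q|=1$.

Let $\cP$ be a unit-intensity Poisson process on $\R^d\times[0,\infty)$. A point $(x,s)\in\cP$ is \emph{accepted} if there is no accepted point $(y,r)$ with $r<s$ and $y\in Q_x$. This rule is almost surely well defined \cite{penrose}. Let $W_t\subseteq\R^d$ be the set of positions accepted by time $t$, and let
$$A_t:=\R^d\setminus(W_t+Q)$$
be the \emph{available set}. We denote the intensity of $W_t$ by $m(t)$ and put $\varphi(t):=\P(o\in A_t)$, where $o$ is the origin. By the Mecke formula,
\begin{equation}\label{eq:mecke}
m(t)=\int_0^t\varphi(s)\dd s.
\end{equation}
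The fraction of space covered at time $t$ is $|C|\,m(t)$. Its limit $\Theta(C):=|C|\,m(\infty)$ is the \emph{saturation density}. For symmetric $C$ we have $|C|=2^{-d}$.

\subsection{The logarithmic law}

The \emph{polar projection body} $\Pi^*Q$ is the unit ball of the norm whose value at a unit vector $u$ is the $(d-1)$-dimensional volume of the projection of $Q$ onto $u^\perp$. The quantity
$$L(C):=-\log|\Pi^*Q|$$
is invariant under volume-preserving affine maps. Writing $\omega_d$ for the volume of the Euclidean unit ball, the inequalities of Zhang \cite{zhang} and Petty \cite{petty} state that $\binom{2d}dd^{-d}\le|\Pi^*Q|\le(\omega_d/\omega_{d-1})^d$. Hence,
\begin{equation}\label{eq:L}
\frac d2\log\frac d{2\pi}\le L(C)\le d\log d.
\end{equation}
Our time horizon is
$$T:=e^{L(C)}(10^4\log d)^{-d}.$$

\begin{theorem}[Logarithmic law]\label{thm:main}
There is an absolute constant $d_0$ such that the following holds for every $d\ge d_0$, every convex body $C\subseteq\R^d$ and every $0\le t\le T$.
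\begin{enumerate}
\item {\bf Available volume.} $\big|(1+t)\varphi(t)-1\big|\le d^{-10}$.
\item {\bf Density.} $\big|m(t)-\log(1+t)\big|\le d^{-10}\log(1+t)\le d^{-8}$.
\item {\bf Decorrelation.} Conditionally on $o\in A_t$, with probability at least $1-10^{-d}$,
$$\big|(1+t)\,|A_t\cap Q|-1\big|\le d^{-10}.$$
\end{enumerate}
\end{theorem}

Since $m$ is increasing and $\log(10^4)<10$, part 2 at time $T$ gives the following bound.

\begin{corollary}[Saturation density]\label{cor:sat}
For $d\ge d_0$ and every convex body $C\subseteq\R^d$,
$$\Theta(C)\ge\frac{|C|}{|C-C|}\big(L(C)-d\log\log d-10d\big).$$
In particular, $\Theta(C)\ge(1/2-o(1))2^{-d}d\log d$, uniformly over symmetric $C$.
\end{corollary}

\begin{remark}\label{rem:upper}
The theory of random coverings \cite{janson} suggests that independent translates of $Q$ stop leaving holes at intensity $L(C)+O(d\log\log d)$. We therefore expect that $m(\infty)=(1+o(1))L(C)$, so that Theorem \ref{thm:main} describes all but a vanishing fraction of the accepted particles. We have not proved this. After time $T$, a single hole may carry a substantial part of the available volume around it, and our estimates cease to apply.
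\end{remark}

\section{Examples}\label{sec:ex}

\begin{example}[Cubes]
For $Q=[-1/2,1/2]^d$, the body $\Pi^*Q$ is the $\ell_1$-unit ball. Hence $L(C)=\log(d!/2^d)$, and the parking constant of R\'enyi and Pal\'asti is at least $(1-o(1))2^{-d}d\log d$.

In this example, the upper bound on $m(t)$ cannot be explained by a lack of good packings. Place cells of side $1/4$ on a grid of spacing $3/4$, and keep one arrival from each nonempty cell. For $t\ge4^d$, this produces a packing of intensity at least $(1-1/e)(4/3)^d$. From the same arrivals, RSA extracts intensity at most $d\log d+1$, and it does so for all times up to $d^{(1-o(1))d}$.
\end{example}

\begin{example}[Balls and products]
For a Euclidean ball, Petty's inequality is an equality and $L(C)=\frac12d\log d+O(d)$. If $C=C_1\times C_2$ with $C_1\subseteq\R^n$, then the norm defining $\Pi^*Q$ is the sum of the norms of the two factors, so that $L(C)=L(C_1)+L(C_2)+\log\binom dn$. Thus, the product of an $\lfloor\alpha d\rfloor$-dimensional cube with a ball has $L(C)\sim\frac{1+\alpha}2d\log d$. Every leading constant between $1/2$ and $1$ occurs.
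\end{example}

\begin{example}[Random geometric graphs]
Consider the random geometric graph on a Poisson process in $\R^d$, for an arbitrary norm and with mean degree $t$. Examining the vertices in random order and keeping each one that has no kept neighbor is RSA up to time $t$. Hence, for every $\varepsilon>0$, this independent set contains a fraction $(1+o(1))\log(1+t)/t$ of the vertices, uniformly over all norms and all $0<t\le d^{(1/2-\varepsilon)d}$.
\end{example}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first pass to a large torus. Then, we state two auxiliary results, Propositions \ref{prop:spec} and \ref{prop:conc}, and deduce the theorem from them. Throughout, $d$ exceeds a sufficiently large absolute constant, and the constants in $O(\cdot)$ are absolute. We put
$$w_t:=1+t,\qquad\delta:=d^{-20},\qquad\theta:=d^{-200},\qquad\zeta:=5^{-d},\qquad\nu:=d^{-0.24d}.$$
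By \eqref{eq:L}, we have $T\ge1$ and $w_T\le d^d$.

\subsection{Preliminaries}

Let $k(x):=|Q\cap Q_x|$, and consider the symmetric sets
$$N:=\{k>\theta\}\subseteq N':=\{k>\theta/2\}\subseteq2Q.$$
By \cite[Theorem 1]{schm}, we have $\{k>a\}\subseteq\log(1/a)\,\Pi^*Q$ for $0<a<1$. Therefore,
\begin{equation}\label{eq:N}
w_T|N'|\le2T(201\log d)^d|\Pi^*Q|\le40^{-d}.
\end{equation}

By John's theorem, after a volume-preserving linear map, $Q$ lies between the centered Euclidean balls of radii $1/(2\sqrt d)$ and $d$. Let $\T:=\R^d/d^{3d}\Z^d$. We run RSA on $\T$ with the points of $\cP$ that lie in the centered fundamental cube.

To compare the two processes, call $(x_1,s_1),\dots,(x_n,s_n)\in\cP$ a \emph{chain} if $x_1\in2Q$, $x_{i+1}\in Q_{x_i}$ and $T\ge s_1>\dots>s_n$. The expected number of chains of length $n$ is $2^dT^n/n!$, which is at most $e^{-n}$ for $n=d^{2d}$. If there is no chain of this length, then all chains and their neighborhoods stay inside the fundamental cube. In that case, $A_t\cap Q$ is the same in both processes for all $t\le T$. Thus, up to an event of probability $\exp(-d^{2d})$, we may work on $\T$. From now on, $A_t$, $W_t$ and $\varphi$ refer to the torus, and $(\cF_t)_{t\ge0}$ is the natural filtration of the arrivals.

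\subsection{Regular and stable states}

Define $Kf(x):=\int_{Q_x}f(y)\dd y$ and, for a Borel set $A\subseteq\T$, put $K_Af:=\one_AK(\one_Af)$. To a pair $(A,w)$ with $w\ge1$ we associate the function $\mu:=w\one_A$, which we also regard as a measure. The norm of $L^p(\mu)$ is denoted by $\|\cdot\|_{p,\mu}$. We call $(A,w)$ \emph{regular} if
\begin{enumerate}
\item[(R1)] $\mu(Q_x\cap Q_y)\le(1+\delta)k(x-y)+\delta\zeta$ for all $x,y\in\T$;
\item[(R2)] the set $Z:=\{z\colon\mu(Q_z)<1-\delta\}$ satisfies $w|Z\cap Q_x|\le\delta$ for all $x\in\T$.
\end{enumerate}
An exceptional set is needed in (R2), since $\mu(Q_z)$ vanishes at every accepted position $z$. We call $(A,w)$ \emph{stable} if for all $x,y\in\T$ and $f\in L^2(\mu)$,
\begin{enumerate}
\item[(S1)] $\mu(Q_x\cap Q_y)\le(1+3\delta)k(x-y)+\zeta$, and in particular $\mu(Q_x)\le1+4\delta$;
\item[(S2)] $\int f\cdot wK_Af\dd\mu\ge-0.22\,\|f\|_{2,\mu}^2$;
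\item[(S3)] $\|wK_Af\|_{2,\mu}\le d^{-2}\|f\|_{2,\mu}+\nu\|f\|_{1,\mu}$.
\end{enumerate}
Property (S2) limits the growth rate of perturbations, while (S3) expresses that few of them grow at all.

\begin{proposition}[Regular states remain stable]\label{prop:spec}
If $(A,w)$ is regular, $A'\subseteq A$ and $w\le w'\le(1+\delta)w$, then $(A',w')$ is stable.
\end{proposition}

Put $t_j:=(1+\delta)^j-1$. Let $\sigma$ be the first time $t_j\le T$ at which $(A_{t_j},w_{t_j})$ is not regular, with $\sigma:=\infty$ if there is none. The initial state is regular and $A_t$ decreases in $t$. Hence, by Proposition \ref{prop:spec},
\begin{equation}\label{eq:stable}
(A_t,w_t)\text{ is stable for all }t\le\sigma\wedge T.
\end{equation}
The endpoint $t=\sigma$ is included, which will allow us to close the induction. We write
$$\mu_t:=w_t\one_{A_t},\qquad a(t):=w_t\varphi(t),\qquad\varepsilon(t):=e^{-d^{50}}+e^{d^3}\P(\sigma<t).$$
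By translation invariance, $\E[\mu_t(S)]=a(t)|S|$ for every Borel set $S$.

\begin{proposition}[Concentration]\label{prop:conc}
Let $t\le T$, $x,y\in\T$ and $S:=Q_x\cap Q_y$. Then,
\begin{enumerate}
\item $\P\big(\mu_t(S)>a(t)|S|+\delta^2(|S|+\zeta)\big)\le\varepsilon(t)$;
\item $\P\big(\mu_t(Q_x)<a(t)-\delta^2,\ x\notin W_t+N\big)\le\varepsilon(t)$.
\end{enumerate}
\end{proposition}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $q_j:=\P(\sigma\le t_j)+e^{-d^{50}}$. We show by induction that
\begin{equation}\label{eq:ind}
q_j\le\exp(4jd^3-d^{50})\qquad\text{whenever }t_j\le T.
\end{equation}
This is clear for $j=0$. Assume it for some $j$ with $t_j\le T$. Since $j\le d^{22}$, for all $t\le t_{j+1}\wedge T$ we have
\begin{equation}\label{eq:eps}
\varepsilon(t)\le e^{d^3}q_j\le e^{-d^{49}}.
\end{equation}

{\bf Step 1: the mean.} While it is available, the origin is removed at rate $|A_t\cap Q|$. Thus $\varphi'(t)=-\E[\one_{A_t}(o)|A_t\cap Q|]$, that is,
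$$w_ta'(t)=a(t)-a(t)^2-w_t\E\big[\one_{A_t}(o)\big(\mu_t(Q)-a(t)\big)\big].$$
The sets $z+Q/2$ with $z\in W_t$ are disjoint, so $W_t$ has intensity at most $2^d$. By \eqref{eq:N},
\begin{equation}\label{eq:near}
w_t\P(o\in W_t+N)\le2^dw_t|N|\le20^{-d}.
\end{equation}
Since $0\le\mu_t(Q)\le w_t$, Proposition \ref{prop:conc} with $x=y=o$ gives, for $t\le t_{j+1}\wedge T$,
$$\big|w_ta'(t)-a(t)+a(t)^2\big|\le2\delta^2a(t)+w_t^2\varepsilon(t)+a(t)\big(w_t\varepsilon(t)+20^{-d}\big)\le3\delta^2(1+a(t)).$$
Hence $a'(t)<0$ when $a(t)=1+10\delta^2$, and $a'(t)>0$ when $a(t)=1-10\delta^2$. As $a(0)=1$, we obtain
\begin{equation}\label{eq:a}
|a(t)-1|\le10\delta^2\qquad\text{for all }t\le t_{j+1}\wedge T.
\end{equation}

{\bf Step 2: regularity.} Suppose that $t:=t_{j+1}\le T$. Let $\Gamma\subseteq\T$ be the grid of spacing $d^{-3d-1}$, which has at most $e^{d^3}$ points. For every $x\in\T$ there is $x'\in\Gamma$ with $x-x'\in d^{-3d}Q$, and then
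\begin{equation}\label{eq:net}
w_t|Q_x\triangle Q_{x'}|\le2d^d\big((1+d^{-3d})^d-1\big)\le d^{-d}.
\end{equation}
Outside an event of probability $2e^{2d^3}\varepsilon(t)$, none of the events in Proposition \ref{prop:conc} occurs for points of $\Gamma$. We claim that $(A_t,w_t)$ is then regular.

Indeed, \eqref{eq:a} and \eqref{eq:net} give $\mu_t(Q_x\cap Q_y)\le(1+11\delta^2)k(x-y)+\delta^2\zeta+5d^{-d}$ for all $x,y$, which implies (R1). Next, if $z\in Z$, then the associated grid point satisfies $\mu_t(Q_{z'})<a(t)-\delta^2$. Hence $z'\in W_t+N$, and $z\in W_t+N'$ by \eqref{eq:net}. A set $u+N'$ with $u\in W_t$ meets $Q_x$ only if $u\in x+3Q$, and by comparing volumes there are at most $7^d$ such $u$. Thus $w_t|Z\cap Q_x|\le7^d40^{-d}\le\delta$, which is (R2).

By \eqref{eq:eps}, we conclude that $q_{j+1}\le q_j+2e^{3d^3}q_j\le e^{4d^3}q_j$. This proves \eqref{eq:ind}.

{\bf Step 3: conclusion.} We now know \eqref{eq:a} and $\varepsilon(t)\le e^{-d^{49}}$ for all $t\le T$. After returning to $\R^d$, this gives part 1, and part 2 follows from \eqref{eq:mecke}. By Proposition \ref{prop:conc} and \eqref{eq:near}, the inequality in part 3 fails with probability at most $2\varepsilon(t)+20^{-d}/w_t+\exp(-d^{2d})$. Dividing by $\varphi(t)\ge1/(2w_t)$ proves part 3.
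\end{proof}

\section{Proof of Proposition \ref{prop:spec} -- spectral estimates}\label{sec:spec}

We first establish the analogues of (S2) and (S3) for Lebesgue measure and then transfer them to regular states. In this section, $\|\cdot\|$ is the norm of $L^2(\T)$ or the associated operator norm, and $\kappa:=0.218$.

\begin{lemma}[Spectrum of a convex body]\label{lem:K}
The operator $K+\kappa$ is positive semidefinite, and for every $f\in L^2(\T)$,
$$\|Kf\|\le\delta\|f\|+d^{-0.245d}\|f\|_1.$$
\end{lemma}

\begin{proof}
The eigenvalues of $K$ have the form $\E[\cos\langle\xi,X\rangle]$, with $X$ uniform in $Q$. For $\xi\ne0$, Brunn's theorem shows that $\langle\xi,X\rangle$ has an even density that is nonincreasing on $[0,\infty)$. Its law is therefore a mixture of uniform laws on symmetric intervals. Hence, every eigenvalue is at least $\min_u\sin(u)/u=-0.2172\ldots>-\kappa$.

Let $f_n$ be the density of the sum of $n$ independent copies of $X$. Since $X$ has entropy zero, the entropy power inequality \cite{dct} shows that $f_n$ has entropy at least $\frac d2\log n$. Moreover, $f_n$ is log-concave, so its entropy is at most $d-\log\|f_n\|_\infty$, see \cite{bm}. Thus $\|f_n\|_\infty\le e^dn^{-d/2}$.

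Take $n:=\lceil d/\log d\rceil$. The support of $f_n$ fits into the fundamental cube, so that
$$\|K^nf\|\le\|f_n\|\,\|f\|_1\le(e^2/n)^{d/4}\|f\|_1.$$
As $|u|\le\delta+\delta^{-n}|u|^n$ for all real $u$, the spectral theorem gives $\|Kf\|\le\delta\|f\|+\delta^{-n}\|K^nf\|$. Finally, $\delta^{-n}(e^2/n)^{d/4}\le e^{O(d)}(\log d/d)^{d/4}\le d^{-0.245d}$.
\end{proof}

Now, fix a regular pair $(A,w)$ and let $M$ be multiplication by $\mu^{1/2}$. The operator
$$\cE:=KM^2K-K^2$$
has the symmetric kernel $\cE(x,y)=\mu(Q_x\cap Q_y)-k(x-y)$.

\begin{lemma}[Comparison with Lebesgue measure]\label{lem:E}
The operators $\cE$, $\cE M$ and $M\cE M$ have norm at most $12\sqrt\delta$.
\end{lemma}

\begin{proof}
Let $R$ be the operator with kernel $k(x-y)+\zeta\one_{2Q}(x-y)$, and let $|\cE|$ be the operator with kernel $|\cE(x,y)|$. Since $2Q$ can be covered by $5^d$ translates of $Q$, we have $Rf\le2\sup Kf$ for every $f\ge0$. By (R1), the kernels satisfy
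$$|\cE|\le R\qquad\text{and}\qquad|\cE|\le2\delta R-\cE.$$

Put $\rho:=1+\mu$. By (R1) and the definition of $Z$, we have $(2-\delta)\one_{Z^c}\le K\rho\le2+2\delta$, and hence $R\rho\le6$. For $x\notin Z$, property (R2) gives
$$K(\mu K\rho)(x)\ge(2-\delta)\mu(Q_x\setminus Z)\ge(2-\delta)(1-2\delta)\ge2-5\delta.$$
Therefore, outside $Z$,
$$|\cE|\rho\le12\delta+K^2\rho-K(\mu K\rho)\le19\delta.$$
Thus $|\cE|\rho\le19\delta+6\cdot\one_Z$ everywhere. Since (R2) also gives $K(\rho\one_Z)\le2\delta$, it follows that
$$|\cE|\big(\rho\cdot|\cE|\rho\big)\le19\delta R\rho+6R(\rho\one_Z)\le138\delta.$$
In other words, the operator $B:=\rho^{1/2}|\cE|\rho^{1/2}$ satisfies $B^2\rho^{1/2}\le138\delta\rho^{1/2}$. By the Schur test, $\|B\|^2=\|B^2\|\le138\delta$. The kernel of $B$ dominates the absolute values of the three kernels in the statement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spec}]
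Property (S1) is immediate from (R1). Put $H:=MKM$, $V:=MK$ and $\gamma:=\sqrt\delta$. By (R1) and the Schur test, $\|H\|,\|V\|\le2$. Lemma \ref{lem:E} gives, in operator norm,
\begin{align*}
H^2&=VV^*+M\cE M=VV^*+O(\gamma),\\
V^*V&=K^2+\cE=K^2+O(\gamma),\\
V^*HV&=K^3+K\cE+\cE MV=K^3+O(\gamma).
\end{align*}
Consequently,
$$H^2(H+\kappa)H^2=VV^*(H+\kappa)VV^*+O(\gamma)=VK^2(K+\kappa)V^*+O(\gamma).$$
By Lemma \ref{lem:K}, the main term is positive semidefinite. Hence, every $\lambda$ in the spectrum of $H$ satisfies $\lambda^4(\lambda+\kappa)\ge-O(\gamma)$, so that
\begin{equation}\label{eq:H1}
H\ge-0.219.
\end{equation}

Similarly, $H^4=VK^2V^*+O(\gamma)$. We apply the second part of Lemma \ref{lem:K} to $V^*g=KMg$, whose $L^1$-norm is at most $\|Mg\|_1$. This yields
$$\|H^4g\|\le O(\gamma)\|g\|+2d^{-0.245d}\|Mg\|_1.$$
Since $|u|\le\gamma^{1/4}+\gamma^{-3/4}u^4$ and $\gamma^{1/4}=d^{-5/2}$, we arrive at
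\begin{equation}\label{eq:H2}
\|Hg\|\le\tfrac12d^{-2}\|g\|+\tfrac12\nu\|Mg\|_1.
\end{equation}

Finally, let $f$ vanish outside $A'$ and take $g:=Mf$. Then $Hg=M(wK_Af)$, $\|g\|=\|f\|_{2,\mu}$ and $\|Mg\|_1=\|f\|_{1,\mu}$. Moreover, $K_{A'}f=\one_{A'}K_Af$ and $1\le w'/w\le1+\delta$. Thus, \eqref{eq:H1} and \eqref{eq:H2} imply (S2) and (S3) for $(A',w')$.
\end{proof}

\section{Proof of Proposition \ref{prop:conc} -- concentration}\label{sec:conc}

We bound the increments of the Doob martingale of $\mu_t(S)$. Section \ref{sec:comm} gives an exact formula for these increments, Section \ref{sec:infl} estimates them, and Section \ref{sec:mart} concludes the proof. We write $\E_s:=\E[\,\cdot\mid\cF_s]$ and $\|\cdot\|_{p,s}:=\|\cdot\|_{p,\mu_s}$. Pointwise inequalities between functions on $\T$ are meant almost everywhere.

\subsection{The commutation relation}\label{sec:comm}

The available set is a Markov jump process with bounded total rate. For a bounded functional $F$ of the state, define
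$$\nabla F(A)(z):=\one_A(z)\big(F(A\setminus Q_z)-F(A)\big).$$
Then, the generator is $\cL F(A)=\int\nabla F(A)(z)\dd z$. Let $D_A$ be multiplication by the function $z\mapsto|A\cap Q_z|$, and put $\Delta_A:=D_A-K_A$. On $A$, this is the Laplacian of the graph joining points whose difference lies in $Q$.

\begin{lemma}[Commutation]\label{lem:comm}
It holds that $\nabla\cL F(A)=\cL\nabla F(A)+\Delta_A\nabla F(A)$, where $\cL$ acts on $\nabla F$ separately for each $z$.
\end{lemma}

\begin{proof}
Both sides vanish at $z\notin A$. For $z\in A$, put
$$I:=\int_{A\setminus Q_z}\big(F(A\setminus(Q_z\cup Q_u))-F(A\setminus Q_z)-F(A\setminus Q_u)+F(A)\big)\dd u.$$
Separating the arrivals $u\in Q_z$ from the others gives
$$\nabla\cL F(A)(z)=I-K_A\nabla F(A)(z)\qquad\text{and}\qquad\cL\nabla F(A)(z)=I-D_A\nabla F(A)(z).$$
In the second identity, we used that $\nabla F(A\setminus Q_u)(z)=0$ for $u\in Q_z$.
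\end{proof}

Henceforth, we fix $t$, $x$, $y$ and $S$ as in Proposition \ref{prop:conc}, and put
$$v:=|S|+\zeta,\qquad F(A):=w_t|A\cap S|/v,\qquad F_s:=e^{(t-s)\cL}F,\qquad G_s:=\nabla F_s(A_s).$$
Thus $F_s(A_s)=\E_s[F(A_t)]$, and $G_s(z)$ is the change in this conditional expectation caused by an arrival at $(z,s)$. Note that $|G_s|\le w_t$.

We abbreviate $D_s:=D_{A_s}$, $K_s:=K_{A_s}$ and $\Delta_s:=\Delta_{A_s}$. For $s\le r$, define the $\cF_r$-measurable operators $U_{s,r}$ and $J_{s,r}$ pathwise by
$$\partial_rU_{s,r}=U_{s,r}\Delta_r,\qquad U_{s,s}=\mathrm{Id},\qquad J_{s,r}:=\exp\Big(\int_s^rD_u\dd u\Big).$$
They are bounded on $L^2(\T)$ and on $L^\infty(\T)$, and Lipschitz in $r$. By Lemma \ref{lem:comm}, the process $G_r$ has drift $-\Delta_rG_r$. Similarly, $\one_{A_r}$ has drift $-D_r\one_{A_r}$. Hence, by the product rule,
\begin{equation}\label{eq:mart}
(U_{s,r}G_r)_{s\le r\le t}\quad\text{and}\quad(J_{s,r}\one_{A_r})_{s\le r\le t}\quad\text{are martingales.}
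\end{equation}

\begin{lemma}[Propagator bounds]\label{lem:prop}
Let $s\le r\le t$. Let $f$ be a bounded $\cF_r$-measurable random function that vanishes outside $A_r$, and vanishes identically on $\{\sigma<r\}$. Then,
\begin{enumerate}
\item $\|\E_s[J_{s,r}f]\|_{p,s}^p\le2\,\E_s\big[\|f\|_{p,r}^p\big]$ for $p\in\{1,2\}$;
\item $\|\E_s[U_{s,r}f]\|_{2,s}^2\le(w_r/w_s)^{0.45}\,\E_s\big[\|f\|_{2,r}^2\big]$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Part 1.} By \eqref{eq:mart}, we have $\E_s[J_{s,r}\one_{A_r}]\le1$. Hence, Jensen's inequality gives $|\E_s[J_{s,r}f]|^p\le\E_s[J_{s,r}|f|^p]$. On $\{\sigma\ge r\}$, \eqref{eq:stable} and (S1) show that $J_{s,r}\le(w_r/w_s)^{1+4\delta}\le2w_r/w_s$. It remains to multiply by $w_s$ and integrate over $\T$.

{\bf Part 2.} Put $g:=\E_s[U_{s,r}f]$. This function vanishes outside $A_s$, and identically on $\{\sigma<s\}$. So, assume that $\sigma\ge s$. The adapted process $h_u:=U_{s,u}^*g$ solves $\partial_uh_u=\Delta_uh_u$. Each $z\in A_u$ is removed at rate $|A_u\cap Q_z|$, so that $Y_u:=\int_{A_u}h_u^2$ has drift
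$$2\int_{A_u}h_u\Delta_uh_u-\int_{A_u}h_uD_uh_u=\int_{A_u}h_uD_uh_u-2\int h_uK_uh_u.$$
For $u\le\sigma$, properties (S1) and (S2) bound this by $(1+4\delta+0.44)Y_u/w_u\le1.45\,Y_u/w_u$. Thus, $w_u^{-1.45}Y_u$ stopped at $\sigma$ is a supermartingale, and
$$\E_s\big[Y_r\one\{\sigma\ge r\}\big]\le(w_r/w_s)^{1.45}\int g^2.$$
Since $\int g^2=\E_s[\int h_rf]$, the Cauchy--Schwarz inequality gives $\int g^2\le(w_r/w_s)^{1.45}\E_s[\int f^2]$. Multiplying by $w_s$ proves the claim.
\end{proof}

\subsection{The influence of one particle}\label{sec:infl}

Applied directly to $G_t$, part 2 of Lemma \ref{lem:prop} may lose a factor $d^{0.225d}$. We therefore first expand $U_{s,t}$ to order $d$. By (S3), these $d$ steps gain more than the remaining evolution can lose. Put
$$p_s:=\P(\sigma<t\mid\cF_s)\qquad\text{and}\qquad\beta:=d^2\sqrt\theta=d^{-98}.$$

\begin{lemma}[Influence bound]\label{lem:infl}
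Let $s\le t$. Almost surely on $\{p_s\le e^{-d^3}\}$,
\begin{enumerate}
\item $\|G_s\|_{2,s}\le8\sqrt\theta$;
\item $G_s\le\beta$;
\item if $x=y$, then $G_s\ge-\beta$ outside $x+N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g:=G_t\one\{\sigma\ge t\}$ and $\widetilde G_s:=\E_s[U_{s,t}g]$. We first prove deterministic bounds for $\widetilde G_s$, and then compare it with $G_s$.

{\bf Step 1: the terminal value.} We have $G_t(z)=-\one_{A_t}(z)\mu_t(S\cap Q_z)/v$. On $\{\sigma\ge t\}$, property (S1) gives $\mu_t(S)\le2v$. It also shows that $\mu_t(Q_u\cap Q_{u'})$ is always at most $2$, and is at most $3\theta$ if $u-u'\notin N$. By \eqref{eq:N}, we have $w_t|N|\le\theta v$. Hence, by Fubini's theorem, $\|g\|_{1,t}\le4$ and
$$\|g\|_{2,t}^2\le\frac1{v^2}\int_S\int_S\mu_t(Q_u\cap Q_{u'})\,\mu_t(\mathrm du)\,\mu_t(\mathrm du')\le\frac{2v}{v^2}\big(6\theta v+2\theta v\big)=16\theta.$$
Moreover, $g\le0$. If $x=y$, then $g\ge-3\theta$ outside $x+N$.

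{\bf Step 2: the expansion.} Define
$$G_s^{(0)}:=\E_s[J_{s,t}g]\qquad\text{and}\qquad G_s^{(j+1)}:=\int_s^t\E_s\big[J_{s,r}K_rG_r^{(j)}\big]\dd r.$$
Each $G_r^{(j)}$ vanishes outside $A_r$ and on $\{\sigma<r\}$. Differentiating $U_{s,r}J_{r,u}$ in $r$ gives the Duhamel formula $U_{s,u}=J_{s,u}-\int_s^uU_{s,r}K_rJ_{r,u}\dd r$. We iterate it $d$ times and use the tower property to obtain
\begin{equation}\label{eq:dyson}
\widetilde G_s=\sum_{j=0}^{d-1}(-1)^jG_s^{(j)}+(-1)^d\int_s^t\E_s\big[U_{s,r}K_rG_r^{(d-1)}\big]\dd r.
\end{equation}
Write $\lambda_s:=\log(w_t/w_s)\le d\log d$. We claim that almost surely
\begin{equation}\label{eq:terms}
\|G_s^{(j)}\|_{1,s}\le8\,\frac{(4\lambda_s)^j}{j!}\qquad\text{and}\qquad\|G_s^{(j)}\|_{2,s}\le\big(6\sqrt\theta\,d^{-2j}+8\nu\big)\frac{(4\lambda_s)^j}{j!}.
\end{equation}
For $j=0$, this follows from Step 1 and part 1 of Lemma \ref{lem:prop}. If it holds for $j$, then (S1) and (S3) give
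\begin{equation}\label{eq:step}
\|K_rG_r^{(j)}\|_{1,r}\le\frac{16}{w_r}\,\frac{(4\lambda_r)^j}{j!}\qquad\text{and}\qquad\|K_rG_r^{(j)}\|_{2,r}\le\frac{6\sqrt\theta\,d^{-2j-2}+16\nu}{w_r}\,\frac{(4\lambda_r)^j}{j!}.
\end{equation}
Part 1 of Lemma \ref{lem:prop} costs at most a factor $2$ in either norm, and
$$\int_s^t\frac{(4\lambda_r)^j}{j!}\,\frac{\mathrm dr}{w_r}=\frac14\,\frac{(4\lambda_s)^{j+1}}{(j+1)!}.$$
This proves \eqref{eq:terms} for $j+1$.

For the last term in \eqref{eq:dyson}, we combine \eqref{eq:step} with part 2 of Lemma \ref{lem:prop}. Its norm is at most $d^{0.225d}$ times the second bound in \eqref{eq:terms} for $j=d$. Since $\sum_{j\le d}(4\lambda_s)^j/j!\le(4e\log d)^d$, we conclude that
\begin{equation}\label{eq:L2}
\|\widetilde G_s\|_{2,s}\le6\sqrt\theta\,e^{4\lambda_s/d^2}+d^{0.225d}(4e\log d)^d\big(6d^{-2d}+8d^{-0.24d}\big)\le7\sqrt\theta.
\end{equation}
The last inequality is where $\kappa<1/4$ is needed.

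{\bf Step 3: pointwise bounds.} Differentiating $J_{s,r}U_{r,t}$ in $r$ gives the second Duhamel formula $U_{s,t}=J_{s,t}-\int_s^tJ_{s,r}K_rU_{r,t}\dd r$. Hence,
$$\widetilde G_s=G_s^{(0)}-\int_s^t\E_s\big[J_{s,r}K_r\widetilde G_r\big]\dd r.$$
The function $\widetilde G_r$ vanishes on $\{\sigma<r\}$. Otherwise, the Cauchy--Schwarz inequality, (S1) and \eqref{eq:L2} give $|K_r\widetilde G_r|\le10\sqrt\theta\,\one_{A_r}/w_r$. By the second martingale in \eqref{eq:mart},
\begin{equation}\label{eq:sup}
|\widetilde G_s-G_s^{(0)}|\le10\sqrt\theta\,d\log d\le\beta/3.
\end{equation}
The same martingale and Step 1 show that $G_s^{(0)}\le0$, and that $G_s^{(0)}\ge-3\theta\ge-\beta/3$ outside $x+N$ if $x=y$.

{\bf Step 4: removing the indicator.} If $p_s\le e^{-d^3}$, then $\sigma\ge s$. Optional stopping in \eqref{eq:mart} at time $\sigma\wedge t$ gives
$$G_s-\widetilde G_s=\E_s\big[U_{s,\sigma}G_\sigma\one\{\sigma<t\}\big].$$
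For $r\le\sigma\wedge t$, the norm of $\Delta_r$ on $L^\infty(\T)$ is at most $3/w_r$. Thus $|G_s-\widetilde G_s|\le w_t^4e^{-d^3}$. Since $w_t|\T|=e^{O(d^2\log d)}$, this difference is at most $\theta$ both pointwise and in $\|\cdot\|_{2,s}$. Together with \eqref{eq:L2} and \eqref{eq:sup}, this proves all three claims.
\end{proof}

\subsection{The martingale estimate}\label{sec:mart}

\begin{proof}[Proof of Proposition \ref{prop:conc}]
Let $\overline\cP$ be the compensated Poisson measure on $\T\times[0,t]$. Suppose that $\psi$ is bounded and predictable, with $\psi\le\beta$ almost everywhere and $\iint\psi^2\dd z\dd s\le\beta^2$ almost surely. The usual exponential supermartingale and the inequality $e^u-1-u\le u^2$ for $u\le1$ give
\begin{equation}\label{eq:exp}
\P\Big(\int\psi\dd\overline\cP\ge\delta^2/3\Big)\le\exp\Big(1-\frac{\delta^2}{3\beta}\Big)\le e^{-d^{50}}.
\end{equation}

Let $\tau$ be the first time at which a right-continuous version of the martingale $(p_s)_{s\le t}$ reaches $[e^{-d^3},1]$, with $\tau:=\infty$ if it never does. By Doob's inequality, $\P(\tau\le t)\le e^{d^3}\P(\sigma<t)$. Put
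$$\psi(z,s):=\nabla F_s(A_{s-})(z)\,\one\{s\le\tau\}.$$
By Lemma \ref{lem:infl} and Fubini's theorem, $\psi\le\beta$ almost everywhere and
$$\iint\psi^2\dd z\dd s\le64\theta\int_0^t\frac{\mathrm ds}{w_s}\le\beta^2.$$
On $\{\tau>t\}$, It\^o's formula gives
$$\frac{\mu_t(S)-a(t)|S|}v=F(A_t)-\E[F(A_t)]=\int\psi\dd\overline\cP.$$
Hence, part 1 follows from \eqref{eq:exp}.

For part 2, take $y=x$, so that $v\le2$, and put $\psi'(z,s):=-\psi(z,s)\one\{z\notin x+N\}$. By part 3 of Lemma \ref{lem:infl}, inequality \eqref{eq:exp} also applies to $\psi'$. If $x\notin W_t+N$, then no arrival in $x+N$ has been accepted, so this region contributes only through the compensator. Therefore,
$$\int\psi\dd\overline\cP\ge-\int\psi'\dd\overline\cP-\beta t|N|\ge-\int\psi'\dd\overline\cP-\beta.$$
If moreover $\tau>t$ and $\mu_t(Q_x)<a(t)-\delta^2$, then the left-hand side is less than $-\delta^2/2$. This forces $\int\psi'\dd\overline\cP\ge\delta^2/3$, and \eqref{eq:exp} concludes the proof.
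\end{proof}

\end{document}
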